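\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title{Random data well-posedness for wave maps and half-wave maps above $H^{1/2}$ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The wave maps and half-wave maps equations on $\R^{n+1}$, $n\ge2$, are shown to be almost surely locally well-posed for Wiener randomised data in $H^\sigma$, for every $\sigma>\frac12$. For $n\ge4$ and $\sigma>\frac{3n-1}{2(n-1)}$, small randomised data give global scattering solutions with high probability. Both ranges reach below the scaling exponent $\frac n2$.
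\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge2$, and write $\Box=\partial^\alpha\partial_\alpha=\partial_t^2-\triangle$ and $D=-i\nabla_x$. We study two geometric flows on $\R^{n+1}$. The first is the {\it wave maps} equation with a real-analytic Riemannian target. In a chart, identified with $\R^d$, it reads
\begin{equation}\label{eq:wm}
\Box v=-\Gamma(v)(\partial^\alpha v,\partial_\alpha v),
\end{equation}
where the Christoffel symbols $\Gamma$ are real-analytic on $\R^d$. The basic example is $S^d$ in stereographic coordinates. The second is the {\it half-wave maps} equation of \cite{KS}, \cite{LS},
\begin{equation}\label{eq:hwm}
u_t=u\times|D|u,\qquad u=\frac{(2z,\,1-|z|^2)}{1+|z|^2}\in S^2,
\end{equation}
where we take the stereographic coordinate $v=z\in\C=\R^2$ as the unknown. We put $v[t]=(v(t),v_t(t))$ and $\cH^\sigma=H^\sigma\times H^{\sigma-1}$ for \eqref{eq:wm}, and $v[t]=v(t)$ and $\cH^\sigma=H^\sigma$ for \eqref{eq:hwm}.

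The critical exponent of both problems is $\sigma=\frac n2$. Wave maps are locally well-posed above it \cite{KM}, \cite{KSe}, and globally well-posed for small critical data \cite{Tao}, \cite{Tat}. For half-wave maps, small critical data were treated by Krieger and Sire \cite{KS} for $n\ge5$ and by Kiesenhofer and Krieger \cite{KK} for $n=4$. Later work includes \cite{Liu}, \cite{RS} for $n\ge4$, \cite{Ma} for $n=3$ with angular regularity, and the integrable theory \cite{GL}, \cite{TT} for $n=1$. Below the critical exponent there is no deterministic theory of this kind. For instance, when $n=3$ and the target is $S^3$, rescaled copies of the singular wave map of \cite{Sh} have arbitrarily small data and arbitrarily short life span.

Since the work of Bourgain \cite{Bo} and of Burq and Tzvetkov \cite{BT}, it has been natural to ask whether {\it random} supercritical data behave better. The difficulty for geometric equations is that the nonlinear part of the solution is no smoother than the data. Bringmann, L\"uhrmann and Staffilani \cite{BLS} solved the problem for wave maps with Brownian data when $n=1$. In higher dimensions the closest results concern other equations. They are bounds on Picard iterates for null form models \cite{CCMNS}, local well-posedness for a quadratic derivative wave equation with $n=3$ and $\sigma\ge1.984$ \cite{Br}, and small data global well-posedness for Maxwell--Klein--Gordon slightly below the critical exponent \cite{KLS}. We know of no well-posedness result below the critical exponent for \eqref{eq:wm} or \eqref{eq:hwm} when $n\ge2$. Here we prove one, with a threshold that does not depend on $n$.

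We use the Wiener randomisation of \cite{LM}, \cite{BOP}. Let $\psi\in C_c^\infty((-1,1)^n)$ be real and even, with $\sum_{k\in\Z^n}\psi(\xi-k)=1$. Let $g_k$ be standard complex Gaussians, with $g_0$ real, which are independent apart from the relation $g_{-k}=\overline{g_k}$. For $f\in\cH^\sigma$ put
\[
f^\omega=\sum_{k\in\Z^n}g_k\,\psi(D-k)f .
\]
Each real component of $f$ receives an independent copy of $(g_k)$, which we suppress from the notation. Let $\chi$ be a smooth radial function, equal to $1$ on the unit ball and supported in the ball of radius $2$. For $M=1,2,\ldots$, let $v^M$ be the classical solution of \eqref{eq:wm} or \eqref{eq:hwm} with $v^M[0]=\chi(D/M)f^\omega$.

\begin{thm}\label{thm:local}
Let $n\ge2$, $\frac12<s<\sigma\le1$ and $f\in\cH^\sigma$. For either equation, almost surely there is $T>0$ such that all the $v^M$ exist on $[-T,T]$. As $M\to\infty$, the $v^M[\cdot]$ converge in $C([-T,T];\cH^s)$, and the $v^M$ converge in the H\"older space $C^s([-T,T]\times\R^n)$.
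\end{thm}

\begin{thm}\label{thm:global}
Let $n\ge4$ and $\frac{3n-1}{2(n-1)}<s<\sigma$. In the case of \eqref{eq:wm}, assume that $\Gamma(0)=0$, and intersect the velocity component of the spaces $\cH^r$ with $\dot H^{-1}$. There is $c>0$ such that if $\|f\|_{\cH^\sigma}\le\epsilon\ll1$, then the following holds with probability at least $1-\epsilon^c$. All the $v^M$ are global, and the $v^M[\cdot]$ converge in $L^\infty(\R;\cH^s)$ to a solution which scatters in $\cH^s$ as $t\to\pm\infty$.
\end{thm}

\begin{rem}
Randomisation does not improve Sobolev regularity, compare \cite{BT}. So Theorem~\ref{thm:local} produces wave maps of infinite energy in every dimension. For sphere targets the limit $u$ satisfies $\partial^\alpha(u\wedge\partial_\alpha u)=0$, respectively \eqref{eq:hwm}, in the sense of distributions, because multiplication is continuous on $C^s\times C^{s-1}$ when $s>\frac12$. The threshold in Theorem~\ref{thm:global} is $\frac{11}6$ for $n=4$ and decreases to $\frac32$ as $n$ grows. We do not claim that either threshold is optimal. The proof uses the analyticity of the target.
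\end{rem}

Our multilinear estimates resemble those of \cite{KK}. There the relation $u\cdot u=1$ turns the non-local terms of \eqref{eq:hwm} into trilinear expressions. These are bounded with one factor in $L^2_x$ and two in $L_x^\infty$, at the price of half a derivative on each of the latter. A bound of this shape does not see the dimension. In Section~\ref{sec:est} we prove such bounds for the whole nonlinearity at every regularity above $\frac12$. For \eqref{eq:hwm} they come from the constraint, in the form \eqref{eq:z} below. For \eqref{eq:wm} they come from the null form identity used in \cite{KM}.

The remaining obstacle is that the linear flow propagates $L^2_x$ bounds but not $L^\infty_x$ bounds. We recover the latter from randomness, in Lemma~\ref{lem:upgrade}. Roughly, this says that a holomorphic, translation invariant function of the random data obeys a Bernstein inequality with a very small loss. A Newton scheme with shrinking domains of analyticity, in the manner of Kolmogorov and Moser \cite{Mo}, absorbs the loss. Conditioning on low frequencies and expanding in the remaining Gaussians are ideas from \cite{Br} and from the random tensor theory of Deng, Nahmod and Yue \cite{DNY}. In contrast with those works, we never need to know the coefficients of the expansion.

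\section{Technical preliminaries}\label{sec:prelim}

The summation variables $\lambda,\mu,\nu$ range over $1,2,4,\ldots$. We set $P_1=\chi(D)$ and $P_\lambda=\chi(D/\lambda)-\chi(2D/\lambda)$ for $\lambda>1$, and write $u_\lambda=P_\lambda u$. Frequencies and translations are spatial unless we say otherwise.

We first rewrite \eqref{eq:hwm}; stereographic coordinates are also used for the fractional Schr\"odinger map flow in \cite{Du}. By the singular integral formula for $|D|$, the equation says that
\[
u_t(x)=c_n\,\mathrm{p.v.}\int\frac{u(y)\times u(x)}{|x-y|^{n+1}}\,dy .
\]
Since $|u(y)|=1$, the vector field $p\mapsto u(y)\times p$ is a rotation with unit speed. In the stereographic coordinate it is the quadratic polynomial which vanishes at $z(y)$ and at the antipode $-1/\bar z(y)$, and has derivative $i$ at $z(y)$. Its value at $z(x)$ is
\[
i\big(z(x)-z(y)\big)+i\big(z(x)-z(y)\big)^2\frac{\bar z(y)}{1+|z(y)|^2}.
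\]
Thus \eqref{eq:hwm} is equivalent to
\begin{equation}\label{eq:z}
z_t-i|D|z=i\,\cC\Big(z,z,\frac{\bar z}{1+z\bar z}\Big),
\end{equation}
where
\begin{equation}\label{eq:C}\begin{split}
\cC(a,b,c)&=c_n\int\frac{(a(x)-a(y))(b(x)-b(y))\,c(y)}{|x-y|^{n+1}}\,dy\\
&=a\,[|D|,b]c-[|D|,b](ac).
\end{split}\end{equation}
The form $\cC$ is symmetric in $a,b$, and its derivative falls on the lower of their two frequencies:

\begin{lem}\label{lem:comm}
Let $b$ have frequency $\lesssim\lambda_2$, where $\lambda_2>0$. All Lebesgue exponents below lie in $[1,\infty]$ and obey H\"older's relation.

(i) If $F$ has frequency $\lesssim\lambda_2$, or has Fourier support in a dyadic annulus, then
\[
\|[|D|,b]F\|_{p}\lesssim\lambda_2\|b\|_{p_1}\|F\|_{p_2}.
\]

(ii) If $a,c$ have frequencies $\lesssim\lambda_1,\lambda_3$, with $\lambda_1\ge\max(1,\lambda_2)$ and $\lambda_3\ge1$, then for all $\lambda$
\[
\|P_\lambda\cC(a,b,c)\|_p\lesssim\lambda_2\log\Big(2+\frac{\min(\lambda_1,\lambda_3)}{\lambda_2}\Big)\|a\|_{p_1}\|b\|_{p_2}\|c\|_{p_3}.
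\]
\end{lem}
\begin{proof}
The kernel of $|D|\chi(D/\lambda_2)$ has $L^1$ norm $O(\lambda_2)$, which gives (i) in the first case. On an annulus of radius $\gg\lambda_2$ we may replace $|D|$ by a smooth localisation of it, whose kernel $K$ satisfies $\int|y||K(y)|\,dy\lesssim1$. Then use $\|b(\cdot-y)-b\|_{p_1}\lesssim\lambda_2|y|\|b\|_{p_1}$.

For (ii), use the second line of \eqref{eq:C} and split $c$ and $ac$ into pieces as in (i). If $\lambda\gg\lambda_1$, only $O(1)$ pieces of $c$ contribute to the first term. Otherwise only those of frequency $\lesssim\min(\lambda_1,\lambda_3)$ do. If $\lambda\gg\max(1,\lambda_2)$, only $O(1)$ pieces of $ac$ contribute to the second term. Otherwise only those of frequency $\lesssim\max(1,\lambda_2)$ do.
\end{proof}

We need two facts about a complex polynomial $P\ne0$ of degree at most $m\ge1$ in Gaussian variables. They are hypercontractivity \cite[Theorem 5.10]{Ja} and the Carbery--Wright inequality \cite[Theorem 8]{CW}:
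\begin{equation}\label{eq:hyper}
\|P\|_{L^p_\omega}\le p^{m/2}\|P\|_{L^2_\omega}\quad(p\ge2),\qquad
\PP\big(|P|\le\alpha\|P\|_{L^2_\omega}\big)\le C_1m\,\alpha^{1/m}.
\end{equation}
Here $C_1$ is absolute. If $G$ is an event of positive probability, the choice $\alpha=(\PP(G)/2C_1m)^m$ gives
\begin{equation}\label{eq:remez}
\|P\|_{L^2_\omega}\le\big(Cm/\PP(G)\big)^{2m}\|1_GP\|_{L^2_\omega}.
\end{equation}

From now on the unknown is complexified. For \eqref{eq:wm}, $v$ takes values in $\C^d$, and the conjugation is $v\mapsto\bar v$. For \eqref{eq:z} we replace $\bar z$ by an independent unknown $\tilde z$ which obeys the conjugate equation. Then $v=(z,\tilde z)$, and the conjugation is $(z,\tilde z)\mapsto(\overline{\tilde z},\bar z)$. We call $v$ {\it real} if the conjugation fixes it. In each case the Cauchy problem will take the form
\begin{equation}\label{eq:fixed}
v=\cS F+\cN(v),
\end{equation}
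where $F$ is the datum and $\cN(v)$ is a Duhamel operator $\cI$ applied to the nonlinearity. We now define $\cS$, $\cI$ and Banach spaces $X_r\subset Y_r$. Throughout,
\[
\delta=\tfrac16\min(1,\sigma-s),\qquad s\le r\le s+2\delta .
\]

\medskip
{\it The local setting.} Given $0<T\le1$, we rescale time so that $[-T,T]$ becomes $[-1,1]$. This replaces $\nabla_x$ by $T\nabla_x$ and multiplies the initial velocity by $T$. In the definitions below and in the local estimates of Section~\ref{sec:est}, the operators $\partial,\Box,|D|,P_\lambda$ are built from $T\nabla_x$, and the word frequency refers to $T|\xi|$. The randomisation, the mollifiers $\chi(D/M)$ and the spaces $\cH^r$ are not rescaled.

Let $\vartheta\in C_c^\infty((-2,2))$ be real and equal to $1$ on $[-1,1]$. We work with $2\pi$-periodic functions of $t$, specified on $[-\pi,\pi]$. Let $\cI H$ be $\vartheta$ times the solution of the linear equation with source $H$ and zero data. Let
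\[
\cS F=\vartheta\cdot(\text{free solution with datum }F)+(1-\vartheta)P_1F_0,
\]
where $F_0$ is the position component of $F$. Put $E_p=L^\infty_tL^p_x$ for $p=2,\infty$.

For wave maps, let $\|u\|_{\mathcal D_p}=\|u\|_{E_p}+\|\partial u\|_{E_p}+\|\Box u\|_{E_p}$. An {\it atom of level $\mu$} is a function $a$ with $\|a\|_{E_p}\le1$ and $\|a\|_{\mathcal D_p}\le\mu$. Let $\|u\|_{Z_{r,p}}$ be the infimum of $\sum\mu^r|c_\mu|$ over all decompositions $u=\sum c_\mu a_\mu$ with $a_\mu$ an atom of level $\mu$. This is the real interpolation space $(E_p,\mathcal D_p)_{r,1}$, so by \cite[Chapter 3]{BL}
\begin{equation}\label{eq:K}
\|u\|_{Z_{r,2}}\sim\sum_\mu\mu^rK_\mu(u),\qquad K_\mu(u)=\inf_{u=u'+u''}\big(\|u'\|_{E_2}+\mu^{-1}\|u''\|_{\mathcal D_2}\big).
\end{equation}
We set $Y_r=Z_{r,2}$ and $X_r=Z_{r,2}\cap Z_{r,\infty}$. By the Leibniz rule, a product of atoms of levels $\mu,\mu'$, one of them with $p=\infty$, is a bounded multiple of an atom of level $\mu\mu'$. So $Z_{r,\infty}$ is an algebra which acts on $Z_{r,2}$.

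For half-wave maps, let $\cL_\pm=\partial_t\mp i|D|$. Let $Q_\mu^\pm$ be the analogues of $P_\mu$ in the variable $\tau\mp T|\xi|$. They are convolutions in time with unitary weights, and hence bounded on $E_2$. With $u_{\lambda,\mu}=P_\lambda Q^\pm_\mu u$, put
\[
\|u\|_{Z^\pm_{r,p}}=\sum_{\lambda,\mu}(\lambda\mu)^r\big(\|u_{\lambda,\mu}\|_{E_p}+\mu^{-1}\|\cL_\pm u_{\lambda,\mu}\|_{E_p}\big).
\]
For $p=2$ the expression in brackets is at most a constant times
\begin{equation}\label{eq:Q}
\min\Big(\|u_\lambda\|_{E_2},\ \mu^{-1}\big(\|u_\lambda\|_{E_2}+\|\cL_\pm u_\lambda\|_{E_2}\big)\Big).
\end{equation}
We set $Y_r=Z^+_{r,2}\times Z^-_{r,2}$, and obtain $X_r$ by adding the norms with $p=\infty$. We also use the Besov space $B_{r,p}$, with norm $\sum\lambda^r\|\tilde P_\lambda u\|_{E_p}$, where $\tilde P_\lambda$ localises the space-time frequency. Again $B_{r,\infty}$ is an algebra which acts on $B_{r,2}$. Since $u_{\lambda,\mu}$ has space-time frequency $\lesssim\lambda\mu$, we have $Z^\pm_{r,p}\subset B_{r,p}$.

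For both equations, with a constant depending on $T$,
\begin{equation}\label{eq:embed}
\|v[\cdot]\|_{L^\infty_t\cH^s}+\|v\|_{C^s_{t,x}}\lesssim_T\|v\|_{X_s}.
\end{equation}
Only the velocity needs comment. If $a$ is an atom of level $\mu$, then $\|\partial_t^2a_\lambda\|_{E_2}\lesssim\mu+\lambda^2$. Interpolating in time, we get $\|\partial_ta_\lambda\|_{E_2}\lesssim\min(\mu,\lambda+\mu^{1/2})$. The sum of these quantities against $\lambda^{s-1}$ is $O(\mu^s)$.

\medskip
{\it The global setting.} Here $T=1$, $t\in\R$, and $\cS$, $\cI$ are the free evolution and the Duhamel operator with no cutoff. Let
\[
q_0=\frac{2(n-1)}{n-3},\qquad\beta=\frac{n+1}{2(n-1)},
\]
so that $s>1+\beta$. The endpoint Strichartz estimate \cite{KT} states that $\|e^{\pm it|D|}F\|_{L^2_tL^{q_0}_x}\lesssim\|F\|_{\dot H^\beta}$. Put $v^*_\lambda=(v_\lambda,\lambda^{-1}\partial_tv_\lambda)$ for wave maps and $v^*_\lambda=v_\lambda$ for half-wave maps, and define
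\begin{align*}
\|v\|_{Y_r}&=\sum_\lambda\lambda^r\big(\|v_\lambda^*\|_{L_t^\infty L_x^2}+\lambda^{-\beta}\|v_\lambda^*\|_{L^2_tL_x^{q_0}}+\lambda^{-1}\|\partial_tv_\lambda^*\|_{L_t^\infty L_x^2}\big),\\
\|v\|_{X_r}&=\|v\|_{Y_r}+\sum_\lambda\lambda^r\big(\|v_\lambda^*\|_{L^\infty_{t,x}}+\lambda^{-\beta}\|v_\lambda^*\|_{L_t^2L_x^\infty}\big).
\end{align*}

In both settings the norms increase with $r$ and are translation invariant. Spatial convolution with an integrable kernel is bounded on $X_r$ and $Y_r$. If $\hat u$ is supported in $|\xi|\le N$, with $N\ge1$, then Bernstein's inequality gives
\begin{equation}\label{eq:bern}
\|u\|_{X_r}\lesssim N^{n/2}\|u\|_{Y_r}.
\end{equation}

\section{The main estimates}\label{sec:est}

The iteration uses the equations only through the next proposition. Put $L_\nu=6+\log(\nu/T)$. Given $\rho>0$, let $U$ be the following convex, translation invariant subset of $X_{s+\delta}$. In the global setting it is the closed ball of radius $\rho$. In the local setting we are also given $R\ge1$ and $0<\eta\le1$, and $U$ consists of the sums $v'+v''$ such that
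\begin{equation}\label{eq:U}\begin{split}
&v'=v'(x)\in L^2\text{ is real},\qquad\|v'\|_{L^\infty}\le R,\qquad\operatorname{supp}\widehat{v'}\subset\{T|\xi|\le\eta\},\\
&\|v''\|_{X_{s+\delta}}\le\rho .
\end{split}\end{equation}
Let $U_r$ be the open $\rho$-neighbourhood of $U$ in $X_r$.

\begin{prop}\label{prop:main}
The following statements hold for both equations and in both settings, uniformly in $T$.

(a) We have $\|\cS F\|_{Y_{s+2\delta}}\lesssim\|F\|_{\cH^{s+3\delta}}$.

(b) There is a decomposition $1=\sum_\nu\Delta_\nu$ such that for $s\le r'\le r\le s+2\delta$,
\begin{align}
\|\Delta_\nu u\|_{Y_{r'}}&\lesssim\nu^{r'-r}L_\nu\|u\|_{Y_r},\label{eq:b1}\\
\|\Delta_\nu u\|_{X_{r'}}&\lesssim\nu^{r'-r}L_\nu\Big(\|u\|_{Y_r}+\sum_\ell\|\ell u\|_{L^{q_1}_tL^\infty_x}\Big).\label{eq:b2}
\end{align}
The sum runs over $O(L_\nu)$ linear maps $\ell:Y_r\to L^{q_1}_tL^{q_2}_x$ of norm at most $1$. These depend on $\nu$ and $r$, and each has its own exponents $2\le q_1,q_2\le L_\nu$. The maps $\Delta_\nu$ and $\ell$ commute with translations and spatial convolutions, and their outputs have Fourier support in $|\xi|\lesssim\nu/T$.

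(c) Let $\rho$ and $\eta$ be small, depending on $R$ in the local setting, and let $s\le r\le s+\delta$. Then $\cN:U_r\to Y_r$ is holomorphic and commutes with translations and conjugation. Its derivative at $v$ extends to an operator $\cA(v)$ on $Y_r$, which depends holomorphically on $v\in U_r$ and satisfies
\[
\|\cA(v)\|_{Y_r\to Y_r}\le\tfrac12 .
\]
\end{prop}

Part (c) rests on three multilinear estimates. In the first two, one of $p_1,p_2,p_3$ equals $2$ and the others equal $\infty$. Each side of these estimates then contains exactly one $L^2_x$ norm, so a dilation reduces them to $T=1$.

\begin{lem}\label{lem:wm}
In the local setting, $W(a,b,c)=\cI(c\,\partial^\alpha a\,\partial_\alpha b)$ satisfies
\[
\|W(a,b,c)\|_{Z_{r,2}}\lesssim\|a\|_{Z_{r,p_1}}\|b\|_{Z_{r,p_2}}\|c\|_{Z_{r,p_3}}.
\]
If $p_2=\infty$, the norm of $b$ may be replaced by $\|\partial b\|_{L^\infty}+\|\Box b\|_{L^\infty}$.
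\end{lem}
\begin{proof}
It is enough to treat atoms $a,b,c$ of levels $\mu_1,\mu_2,\mu_3$, and by symmetry we take $\mu_1\ge\mu_2$. The form is then extended from the dense subspaces $\mathcal D_p$. Mollification shows that the extension is given by the original formula whenever $\partial a,\partial b\in E_2\cap E_\infty$.

The energy inequality and integration by parts in Duhamel's formula give
\begin{gather*}
\|\cI H\|_{\mathcal D_2}\lesssim\|H\|_{E_2},\qquad\|\cI\partial^\alpha H_\alpha\|_{E_2}\lesssim\sum_\alpha\|H_\alpha\|_{E_2},\\
\cI\Box H=\vartheta\Big(H-\cos(t|D|)H(0)-\frac{\sin(t|D|)}{|D|}H_t(0)\Big).
\end{gather*}
In the applications below, $H_0$ and $H_t$ are weakly continuous in $L^2$, so their traces obey the same bounds as their $E_2$ norms. The last formula yields $K_\mu(\cI\Box H)\lesssim\|H\|_{E_2}+\mu^{-1}\|H_t\|_{E_2}$.

We estimate $K_\mu(W)$ in three ways. The first bound above gives $K_\mu(W)\lesssim\mu_1\mu_2/\mu$. The identity
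\[
2c\,\partial^\alpha a\,\partial_\alpha b=\Box(abc)-2\partial^\alpha(ab\,\partial_\alpha c)+ab\,\Box c-ac\,\Box b-bc\,\Box a
\]
gives $K_\mu(W)\lesssim\mu_3+\mu_1/\mu$. The identity
\[
c\,\partial^\alpha a\,\partial_\alpha b=\partial^\alpha(ac\,\partial_\alpha b)-a\,\partial^\alpha c\,\partial_\alpha b-ac\,\Box b
\]
gives $K_\mu(W)\lesssim\mu_2\mu_3$. Together they imply
\[
K_\mu(W)\lesssim\min\Big(\frac{\mu_1\mu_2}\mu,\mu_3\Big)+\min\Big(\frac{\mu_1}\mu,\mu_2\mu_3\Big).
\]
Since $\frac12<r<1$, \eqref{eq:K} now gives
\[
\|W\|_{Z_{r,2}}\lesssim(\mu_1\mu_2)^r\mu_3^{1-r}+\mu_1^r(\mu_2\mu_3)^{1-r}\lesssim(\mu_1\mu_2\mu_3)^r .
\]
For the last assertion we leave $b$ undecomposed. The first and third estimates give
\[
K_\mu(W)\lesssim\big(\|\partial b\|_{L^\infty}+\|\Box b\|_{L^\infty}\big)\min(\mu_1/\mu,\mu_3),
\]
and we sum in the same way.
\end{proof}

\begin{lem}\label{lem:hwm}
In the local setting, $W(a,b,c)=\cI\,\cC(a,b,c)$ satisfies
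\[
\|W(a,b,c)\|_{Z^\pm_{r,2}}\lesssim\|a\|_{Z^\pm_{r,p_1}}\|b\|_{Z^\pm_{r,p_2}}\|c\|_{B_{r,p_3}},
\]
where $\cI$ is the Duhamel operator of $\cL_\pm$. If $p_2=\infty$ and $b$ has frequency at most $\lambda_2\le1$, the norm of $b$ may be replaced by $\lambda_2^{1/2}\|b\|_{L^\infty}$.
\end{lem}
\begin{proof}
Take the sign $+$. We may assume that $a,b$ are single pieces, with parameters $(\lambda_1,\mu_1)$ and $(\lambda_2,\mu_2)$, $\lambda_1\ge\lambda_2$, and that $c$ is a single piece of space-time frequency $\lambda_3$. We normalise so that $a$, $\mu_1^{-1}\cL_+a$, $b$, $\mu_2^{-1}\cL_+b$ and $c$ have norm at most $1$ in their spaces $E_{p_i}$. Note that $\|\cI H\|_{E_2}+\|\cL_+\cI H\|_{E_2}\lesssim\|H\|_{E_2}$.

{\it (i): $\lambda_3\ge\lambda_2$.} The output has frequency $\lesssim\max(\lambda_1,\lambda_3)$. By \eqref{eq:Q} and Lemma~\ref{lem:comm}(ii),
\[
\|W\|_{Z^+_{r,2}}\lesssim\sum_\lambda\lambda^r\|P_\lambda\cC\|_{E_2}
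\lesssim\max(\lambda_1,\lambda_3)^r\big(\lambda_2\min(\lambda_1,\lambda_3)\big)^{1/2}\le\lambda_2^{1/2}(\lambda_1\lambda_3)^r .
\]
This uses only the size and the frequency of $b$, so it also proves the last assertion.

{\it (ii): $\lambda_3<\lambda_2$.} The output has frequency $\lesssim\lambda_1$, and $\|P_\lambda\cC\|_{E_2}\lesssim\lambda_2$. Substituting $i|D|=\partial_t-\cL_+$ in \eqref{eq:C}, we find $i\cC=\cL_+(abc)+H$, where
\[
H=-ac\,\cL_+b-bc\,\cL_+a-ab\,c_t+i\big(a[|D|,c]b+b[|D|,c]a-ab|D|c\big).
\]
Lemma~\ref{lem:comm}(i) gives $\|H\|_{E_2}\lesssim\mu_1+\mu_2+\lambda_3$, and we have $\|\cI\cL_+(abc)\|_{E_2}\lesssim1$. Hence \eqref{eq:Q} yields
\begin{align*}
\|W\|_{Z^+_{r,2}}&\lesssim\lambda_1^r\sum_\mu\mu^r\min\Big(\frac{\lambda_2}\mu,\ 1+\frac{\mu_1+\mu_2+\lambda_3}\mu\Big)\\
&\lesssim\lambda_1^r\big(\lambda_2^r+(\lambda_2\mu_1\mu_2\lambda_3)^{1/2}\big).
\end{align*}
This suffices because $r>\frac12$.
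\end{proof}

In the global setting we expand $\Gamma(v)$, or $\tilde z/(1+z\tilde z)$ and its conjugate, in a power series. The nonlinearity becomes a sum of $l$-linear terms with $l\ge3$, whose coefficients grow at most exponentially in $l$.

\begin{lem}\label{lem:global}
In the global setting, each such term $H$ satisfies, for every $1\le j\le l$,
\[
\|\cI H(v_1,\ldots,v_l)\|_{Y_r}\le C^l\|v_j\|_{Y_r}\prod_{j'\ne j}\|v_{j'}\|_{X_r}.
\]
The same bound holds for $H$ in $L^1_tH^r$ for half-wave maps, and in $L^1_t(H^{r-1}\cap\dot H^{-1})$ for wave maps.
\end{lem}
\begin{proof}
By the Strichartz estimate it is enough to bound, in the two cases respectively,
\[
\sum_\lambda\lambda^r\|H_\lambda\|_{L_t^1L_x^2\cap L_t^\infty L_x^2},\qquad
\sum_\lambda\lambda^{r-1}\|H_\lambda\|_{L_t^1L_x^2\cap L_t^\infty L_x^2}+\|P_1H\|_{L^1_t\dot H^{-1}}.
\]
Let the factors be dyadic pieces, and let $\lambda'\ge\lambda''$ be the two largest frequencies. For half-wave maps the derivative costs $O(l\lambda'')$, by Lemma~\ref{lem:comm}(ii). For wave maps the two derivatives cost $O(\lambda'\lambda'')$. So the sum over $\lambda$ is at most $C^l(\lambda')^r\lambda''$ times a product of norms given by H\"older's inequality.

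For $L^1_tL^2_x$ we place the factor of frequency $\lambda'$ in $L^\infty_t$, two further factors in $L^2_t$, and the rest in $L^\infty_{t,x}$. We arrange that $v_j$ is one of the first two factors in this list. The three spatial exponents are $(2,\infty,\infty)$ if $v_j$ is the first, and $(n-1,q_0,\infty)$ if it is the second. A factor of frequency $\lambda$ other than the first costs at most $\lambda^{1+\beta}\le\lambda^r$, which is acceptable.

For $L^\infty_tL^2_x$ we place $v_j$ in $L^\infty_tL^2_x$ and the rest in $L^\infty_{t,x}$. For $L^1_t\dot H^{-1}$ we use the spatial exponents $(2,q_0,2n)$. These put $H$ in $L^1_tL^p_x$ with $\frac12+\frac1n<\frac1p<1$, and $P_1$ maps $L^p$ to $\dot H^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
(a) In every case $\|P_\lambda\cS F\|_{Y_r}\lesssim\lambda^r\|P_\lambda F\|_{\cH^0}$. Indeed, for local wave maps $P_\lambda\cS F$ is a multiple of an atom of level $\lambda$. For local half-wave maps we use \eqref{eq:Q}, and in the global setting we use the Strichartz estimate. Since $1+|\xi|\gtrsim\lambda$ on the support of $P_\lambda$, we can sum over $\lambda$.

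(b) For local wave maps put $S_\nu=(1+i\nu^{-1}\Box)^{-1}\tilde P_{\le\nu}$, and let $\Delta_1=S_1$ and $\Delta_\nu=S_\nu-S_{\nu/2}$. For fixed $\xi$, the inverse in $S_\nu$ is a convolution in time. Its kernel has modulus at most $\gamma e^{-\gamma|t|}$, where $\gamma=\frac\nu2\,\big|T^2|\xi|^2-i\nu\big|^{-1/2}$. For $T|\xi|\le2\nu$ we have $1\lesssim\gamma\le\nu^{1/2}$, and the supremum of these kernels has integral $O(L_\nu)$. So $S_\nu$ has norm $O(L_\nu)$ on $E_2$ and on $\mathcal D_2$. Moreover
\[
\|\partial S_\nu u\|_{E_2}\lesssim\nu L_\nu\|u\|_{E_2},\qquad i\nu^{-1}\Box S_\nu=\tilde P_{\le\nu}-S_\nu .
\]
Therefore $S_\nu:E_2\to\mathcal D_2$ has norm $O(\nu L_\nu)$, and $1-S_\nu:\mathcal D_2\to E_2$ has norm $O(\nu^{-1}L_\nu)$. It follows that
\[
\|\Delta_\nu u\|_{E_2}+\nu^{-1}\|\Delta_\nu u\|_{\mathcal D_2}\lesssim L_\nu K_\nu(u)\lesssim L_\nu\nu^{-r}\|u\|_{Y_r},
\]
which gives \eqref{eq:b1}. As the maps $\ell$ we take the components of
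\[
c\,\nu^rL_\nu^{-1}\big(1,\ \nu^{-1}\partial,\ \nu^{-1}\Box\big)\Delta_\nu,
\]
with $c$ small and $(q_1,q_2)=(L_\nu,2)$. Their outputs have time frequency $O(\nu)$, and $\nu^{1/L_\nu}\lesssim1$. So Bernstein's inequality in $t$ gives $\|\ell u\|_{L^\infty_{t,x}}\lesssim\|\ell u\|_{L^{q_1}_tL^\infty_x}$, and \eqref{eq:b2} follows.

For local half-wave maps put $\Delta_\nu=\sum_{\lambda\mu=\nu}P_\lambda Q^\pm_\mu$. The same argument applies with the maps $c\,\nu^r(1,\mu^{-1}\cL_\pm)P_\lambda Q^\pm_\mu\Delta_\nu$, where $\lambda\mu\sim\nu$.

In the global setting put $\Delta_\nu=P_\nu$. The $L^2_tL^\infty_x$ part of the norm is covered by the components of $c\,\nu^{r-\beta}u^*_\nu$, with exponents $(2,q_0)$. For the other part, the function $t\mapsto\nu^r\|u^*_\nu(t)\|_{L^\infty}$ has Lipschitz constant $O(\nu^{1+n/2}\|u\|_{Y_r})$. Averaging it over intervals of length $\nu^{-1-n/2}$ gives
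\[
\nu^r\|u_\nu^*\|_{L^\infty_{t,x}}\lesssim\|u\|_{Y_r}+\nu^r\|u_\nu^*\|_{L^{q_1}_tL^\infty_x},\qquad q_1=L_\nu .
\]
Interpolation between $L^\infty_tL^2_x$ and $L^2_tL^{q_0}_x$ shows that $\nu^r\|u^*_\nu\|_{L^{q_1}_tL^{q_2}_x}\lesssim\|u\|_{Y_r}$ for some $q_2\in[2,q_0]$. So the components of $c\,\nu^ru^*_\nu$ complete the list.

(c) In the global setting Lemma~\ref{lem:global} gives
\begin{equation}\label{eq:cubic}
\|\cN(v)\|_{Y_r}\lesssim\|v\|_{X_r}^3,\qquad\|\cA(v)\|_{Y_r\to Y_r}\lesssim\|v\|^2_{X_r}
\end{equation}
on a small ball, with convergent power series.

In the local setting, let $\Gamma$ also denote the coefficients $\tilde z/(1+z\tilde z)$ and $z/(1+z\tilde z)$. Write $v=v'+v''$, with $v'$ as in \eqref{eq:U} and $\|v''\|_{X_r}<2\rho$. The function $\Gamma$ is holomorphic near the real ball of radius $R$, and the rescaled derivatives of $v'$ are $O(R)$. Hence the Taylor coefficients of order $l$ of $\Gamma$ at $v'$ have norm at most $C_R^{l+1}$ in the algebra $Z_{r,\infty}$, respectively $B_{r,\infty}$. Expanding in $v''$, we see that for small $\rho$ the functions $\Gamma(v)$ and $\Gamma'(v)$ are holomorphic in $v$ and of size $O_R(1)$ in this algebra.

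Now $\cN(v)$ is a sum of terms $W(v,v,\Gamma(v))$, and $\cA(v)\phi$ is a sum of terms
\[
W(\phi,v,\Gamma(v)),\qquad W(v,v,\Gamma'(v)\phi).
\]
Split the second argument as $v'+v''$ and apply Lemma~\ref{lem:wm} or~\ref{lem:hwm}, using its last assertion for $v'$. This gives $\|\cA(v)\|_{Y_r\to Y_r}\lesssim_R\eta^{1/2}+\rho$.
\end{proof}

\section{The iteration}

Let $\|f\|_{\cH^\sigma}\le\epsilon$, where $\epsilon$ need not be small. Set $A=4n+12$ and $\kappa=\delta/15$, and fix an integer $J$ with $\delta(3/2)^{J-1}\ge A+1$. Put
\[
B=2A+2(n+4)(3/2)^J,\qquad N_j=N_0^{(3/2)^j}.
\]
We assume that $N_0^{-B}\le T\le1$. The number $N_0$ is large in terms of the constants above, of $\rho$, and of an upper bound for $\epsilon$.

We embed the data in a holomorphic family, which has one set of parameters for each step of the iteration. For $j\ge-1$, let $\cP_j$ be the set of sequences $\zeta=(\theta_l,y_l)_{l\ge0}$ in $\C\times\C^n$ such that
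\begin{align*}
&(\theta_l,y_l)=(1,0)&&\text{for }l<j,\\
&|\theta_l|\le2^{(l-j)^2}N_l^{4\kappa},\quad|y_l|_\infty\le2^{(l-j)^2}N_l^{-2}&&\text{for }l\ge j .
\end{align*}
These sets are compact in the product topology. They decrease with $j$, and they all contain the constant sequence $\mathbf 1=((1,0),(1,0),\ldots)$. Define
\begin{gather*}
\mathfrak m_k(\zeta,\xi)=\exp\Big(i\sum_ly_l\cdot\xi\Big)\prod_{l:\,N_l<|k|}\theta_l\,e^{-iy_l\cdot k},\\
f^{(j)}(\zeta)=\sum_{|k|\le N_j}g_k\,\mathfrak m_k(\zeta,D)\psi(D-k)f,\qquad
h_j=h_j^M(\zeta)=\cS\chi(D/M)f^{(j+J)}(\zeta).
\end{gather*}
Thus $\theta_l$ multiplies the part of the data with $|k|>N_l$. A real $y_l$ translates the data and rotates the Gaussians with $|k|>N_l$.

\begin{prop}\label{prop:iteration}
Let $G_0$ be an event on which, for all $M$, all $j\ge0$ and all $\zeta\in\cP_0$,
\begin{equation}\label{eq:hyp}
h_j\in U,\qquad\|h_{j+1}-h_j\|_{X_{s+\delta}}\le N_{j+1}^{-A},\qquad\|\cN(h_0)\|_{Y_{s+\delta}}\le N_0^{-A}.
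\end{equation}
Then on $G_0$, outside an event of probability $O(N_0^{-\kappa})$, equation \eqref{eq:fixed} with $F=\chi(D/M)f^\omega$ has a real solution $v^M\in U_s$ for every $M$. These solutions converge in $X_s$, and $\nabla_x^lv^M\in X_s$ for $l\le n+3$.
\end{prop}

We begin with two observations. For large $N_0$ we have $2^{(l+1)^2}\le N_l^\kappa$ for all $l$. Also, the exponential factors in $\mathfrak m_k$ combine to
\[
\exp\Big(i\sum_ly_l\cdot(\xi-k)+i\sum_{l:\,N_l\ge|k|}y_l\cdot k\Big).
\]
Hence for $\zeta\in\cP_{-1}$ and $\xi\in k+[-1,1]^n$,
\begin{equation}\label{eq:mk}
|\mathfrak m_k|\lesssim(1+|k|)^\delta,\qquad\text{and}\qquad|\mathfrak m_k-1|\lesssim N_0^{-1/2}\quad\text{if }|k|\le N_0 .
\end{equation}

Next, let $\pi_j$ be the probability measure on $\cP_j$ under which $(\theta_l,y_l)=(1,0)$ for $l\le j$, while the later coordinates are independent and uniform on their boundary circles. Passing from $\cP_j$ to $\cP_{j+1}$ multiplies the radii with index $j+l$ by $2^{1-2l}$. So the product of the suprema of the corresponding Poisson kernels converges. For a continuous, separately holomorphic function $\Psi$ on $\cP_j$ with values in a Banach space, this gives
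\begin{equation}\label{eq:poisson}
\sup_{\cP_{j+1}}\|\Psi\|\le C_n\int\|\Psi\|\,d\pi_j .
\end{equation}

The following lemma will be used to verify \eqref{eq:hyp}.

\begin{lem}\label{lem:linear}
Outside an event of probability $O(N_0^{-\delta/2})$, for all $\zeta\in\cP_0$ and $j\ge0$,
\begin{gather*}
\|\cS(f^{(j+1)}(\zeta)-f^{(j)}(\zeta))\|_{X_{s+\delta}}\le\epsilon N_j^{-\delta},\qquad
\|\cS(f^{(0)}(\zeta)-f^{(0)}(\mathbf 1))\|_{X_{s+\delta}}\le\epsilon N_0^{-\delta},\\
\|\cS f^{(0)}(\mathbf 1)\|_{X_{s+\delta}}+\|f^{(J)}(\zeta)\|_{\cH^{s+3\delta}}\le\epsilon N_0 .
\end{gather*}
\end{lem}
\begin{proof}
Let $F=\sum g_kF_k$ be a finite sum, with $F_k$ deterministic and $\widehat{F_k}$ supported in $k+[-1,1]^n$. Put $\Sigma^2=\sum\|F_k\|^2_{\cH^{s+3\delta}}$. By almost orthogonality, $\mathbb E\|F\|_{\cH^{s+3\delta}}\lesssim\Sigma$. Take $\ell$ from \eqref{eq:b2} with $r=s+2\delta$, and let $p=L_\nu$. We apply in turn Bernstein's inequality at frequency $\nu/T$, Minkowski's inequality with \eqref{eq:hyper}, and Bernstein's inequality on unit cubes:
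\[
\mathbb E\|\ell\cS F\|_{L^{q_1}_tL^\infty_x}\lesssim\mathbb E\|\ell\cS F\|_{L^{q_1}_tL^p_x}
\lesssim p^{1/2}\Big(\sum_k\|\ell\cS F_k\|^2_{L^{q_1}_tL^p_x}\Big)^{1/2}\lesssim p^{1/2}\Sigma .
\]
Summing \eqref{eq:b2} over $\nu$, with $r'=s+\delta$, we get $\mathbb E\|\cS F\|_{X_{s+\delta}}\lesssim(\log N_0)^3\Sigma$.

Fix $\zeta\in\cP_{-1}$. By \eqref{eq:mk}, the three kinds of sums in the statement have $\Sigma\lesssim\epsilon N_j^{-2\delta}$, $\Sigma\lesssim\epsilon N_0^{-2\delta}$ and $\Sigma\lesssim\epsilon$, respectively. Now apply \eqref{eq:poisson} with $j=-1$, and then Markov's inequality.
\end{proof}

We turn to the passage from $Y_r$ to $X_r$. Put
\[
\Lambda_j=\exp(\log^2N_j),\qquad\Pi_j=\sum_{\nu\le\Lambda_j}\Delta_\nu,
\]
and let $\mathcal F_j$ be the $\sigma$-algebra generated by the $g_k$ with $|k|\le N_j$. For $\Pi_j\phi$, the bound \eqref{eq:bern} loses a power of $\Lambda_j$. The next lemma loses only a power of $N_j$.

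\begin{lem}\label{lem:upgrade}
Fix $M$ and $j\ge0$. Let $\Phi$ be a holomorphic map from a translation invariant open subset of $X_{s+\delta}^{j+1}$ to $Y_r$, which commutes with translations. Let $G$ be an event on which
\[
\phi(\zeta)=\Phi(h_0(\zeta),\ldots,h_j(\zeta))
\]
is defined and satisfies $\|\phi(\zeta)\|_{Y_r}\le1$ for all $\zeta\in\cP_j$. Put $G'=G\cap\{\PP(G|\mathcal F_j)\ge N_j^{-\kappa}\}$. Then $\PP(G\setminus G')\le N_j^{-\kappa}$, and
\[
\PP\Big(G'\cap\Big\{\sup_{\cP_{j+1}}\|\Pi_j\phi\|_{X_r}>\tfrac12N_j^{n+1}\Big\}\Big)\le N_j^{-\log N_j}.
\]
\end{lem}
\begin{proof}
The first claim follows by conditioning on $\mathcal F_j$. For the second, write $N=N_j$ and $p=2\log^2N$, so that $L_\nu\le p$ for $\nu\le\Lambda_j$. Fix all coordinates of $\zeta\in\cP_j$ except $(\theta,y)=(\theta_j,y_j)$. Fix also $\nu\le\Lambda_j$ and one of the maps $\ell$ in \eqref{eq:b2}. We claim that
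\begin{equation}\label{eq:claim}
\big\|1_{G'}\,\ell\phi|_{(\theta,y)=(1,0)}\big\|_{L^p_\omega L^{q_1}_tL^\infty_x}\lesssim N^n .
\end{equation}
Given this, \eqref{eq:b2} and \eqref{eq:poisson} bound the $L^p_\omega$ norm of $1_{G'}\sup_{\cP_{j+1}}\|\Pi_j\phi\|_{X_r}$ by $Cp^3N^n$. Chebyshev's inequality then proves the lemma.

To prove \eqref{eq:claim}, we freeze the $g_k$ with $|k|\le N$ at values for which $\PP(G|\mathcal F_j)\ge N^{-\kappa}$. From here on, norms in $\omega$ refer to the remaining Gaussians. We have
\[
(h_0,\ldots,h_j)=\mathbf h'(y)+\theta\,\mathbf h''(y),
\]
where $\mathbf h'$ is deterministic and $\mathbf h''$ is linear in finitely many of the remaining Gaussians. The slice of $G$ is not empty, so by taking $\theta=0$ we see that $\mathbf h'(y)$ lies in the domain of $\Phi$ for $|y|_\infty\le N^{-2}$. Therefore
\[
\Theta_m(y)=\frac1{m!}\,\ell\,\Phi^{(m)}(\mathbf h'(y))[\mathbf h''(y),\ldots,\mathbf h''(y)]
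\]
is defined for {\it all} values of the remaining Gaussians. It is a polynomial of degree at most $m$ in them, and it is holomorphic in $y$. On $G$, Cauchy's estimate on the disc $|\theta|\le N^{4\kappa}$ gives
\begin{equation}\label{eq:cauchy}
\ell\phi|_{\theta=1}=\sum_{m\ge0}\Theta_m(y),\qquad\|\Theta_m(y)\|_{L^{q_1}_tL^{q_2}_x}\le N^{-4\kappa m}.
\end{equation}

{\it (i): $m>p$.} Bernstein's inequality costs at most $C(\nu/T)^{n/2}\le Ce^{np/2}$. So on $G$ we have $\|\Theta_m(0)\|_{L^{q_1}_tL^\infty_x}\lesssim2^{-m}$.

{\it (ii): $m\le p$.} Let $V(t,x;y)=\|\Theta_m(y)(t,x)\|_{L^2_\omega}$. Apply \eqref{eq:remez} at each point $(t,x)$, then Minkowski's inequality, which is available since $q_1,q_2\ge2$, and then \eqref{eq:cauchy}. The result is
\begin{equation}\label{eq:V}
\|V(\cdot\,;y)\|_{L^{q_1}_tL^{q_2}_x}\le(CpN^\kappa)^{2m}N^{-4\kappa m}\le N^{-\kappa m}.
\end{equation}
For $m=0$ this is immediate, because $\Theta_0$ is deterministic.

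Adding a real vector $x'$ to $y$ translates $\mathbf h'$ and $\mathbf h''$ by $x'$, and replaces $g_k$ by $e^{-ik\cdot x'}g_k$ for $|k|>N$. This replacement preserves the law of the Gaussians. Since $\ell\Phi$ commutes with translations, we obtain
\[
V(t,x;x'+iy')=V(t,x+x';iy')
\]
for real $x',y'$ with $|x'+iy'|_\infty\le N^{-2}$. Now $\Theta_m(0)$ is the average of $\Theta_m(y)$ over this polydisc. So Minkowski's inequality, followed by H\"older's inequality in $x'$, gives
\begin{align*}
V(t,x;0)&\lesssim N^{4n}\int_{|y'|_\infty\le N^{-2}}\int_{|x'|_\infty\le N^{-2}}V(t,x+x';iy')\,dx'\,dy'\\
&\lesssim N^{2n/q_2}\,N^{2n}\int_{|y'|_\infty\le N^{-2}}\|V(t,\cdot\,;iy')\|_{L_x^{q_2}}\,dy' .
\end{align*}
By \eqref{eq:V}, the norm of $V(\cdot\,;0)$ is $O(N^{n-\kappa m})$ in $L^{q_1}_tL^\infty_x$, and hence also in $L^{q_1}_tL^p_x$. Finally, Bernstein's inequality, Minkowski's inequality and hypercontractivity give
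\[
\|\Theta_m(0)\|_{L^p_\omega L^{q_1}_tL^\infty_x}\lesssim\|\Theta_m(0)\|_{L^p_\omega L^{q_1}_tL^p_x}
\le p^{m/2}\|V(\cdot\,;0)\|_{L^{q_1}_tL^p_x}\lesssim2^{-m}N^n .
\]
We sum over $m$ and integrate over the frozen variables to obtain \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:iteration}]
Let $r_j=s+\delta/(j+1)$. Starting from $w_0=0$, define
\[
e_j=\cN(h_j+w_j)-w_j,\qquad\phi_j=\big(1-\cA(h_j+w_j)\big)^{-1}e_j,\qquad w_{j+1}=w_j+\Pi_j\phi_j .
\]
This makes sense as long as $h_l+w_l\in U_{r_l}$ for $l\le j$, which is an open and translation invariant condition on $(h_0,\ldots,h_j)$. Note here that $\Pi_j:Y_{r_j}\to X_{r_j}$ is bounded, by \eqref{eq:b1} and \eqref{eq:bern}. Thus $\phi_j\in Y_{r_j}$ is a holomorphic function of $(h_0,\ldots,h_j)$ which commutes with translations.

We construct events $G_0\supset G_1\supset\cdots$ such that on $G_j$, for all $M$ and all $\zeta\in\cP_j$,
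\begin{equation}\label{eq:ind}
\|w_{l+1}-w_l\|_{X_{r_l}}\le N_l^{n+1-A}\quad(l<j),\qquad\|e_j\|_{Y_{r_j}}\le N_j^{-A}.
\end{equation}
For $j=0$ this is part of \eqref{eq:hyp}. Suppose it holds for $j$. Then $\|w_j\|_{X_{r_j}}\le\rho/4$, so $\phi_j$ is defined and $\|\phi_j\|_{Y_{r_j}}\le2N_j^{-A}$.

The tuple $(h_0,\ldots,h_j)$ does not depend on $M$ once $M\ge2N_{j+J}$. Apply Lemma~\ref{lem:upgrade} to $\frac12N_j^A\phi_j$, with $G=G_j$, for each of the $O(N_{j+J})$ relevant values of $M$. The event $G'$ is the same for all of them. We obtain $G_{j+1}\subset G_j$ with
\[
\PP(G_j\setminus G_{j+1})\le N_j^{-\kappa}+CN_{j+J}N_j^{-\log N_j}\le2N_j^{-\kappa},
\]
on which $\|\Pi_j\phi_j\|_{X_{r_j}}\le N_j^{n+1-A}$ for all $M$ and all $\zeta\in\cP_{j+1}$.

It remains to bound the new error. With $v=h_j+w_j$, we have
\begin{align*}
e_{j+1}={}&\big[\cN(h_{j+1}+w_{j+1})-\cN(h_j+w_{j+1})\big]\\
&+\big[\cN(v+\Pi_j\phi_j)-\cN(v)-\cA(v)\Pi_j\phi_j\big]+(1-\cA(v))(1-\Pi_j)\phi_j .
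\end{align*}
We estimate the three terms in $Y_{r_{j+1}}$. The first is at most $\frac12N_{j+1}^{-A}$, by \eqref{eq:hyp} and the convexity of $U$. By Cauchy's estimate for $\cA$, the second is
\[
O\big(\rho^{-1}N_j^{2n+2-2A}\big)=O\big(\rho^{-1}N_j^{-4}N_{j+1}^{-A}\big).
\]
For the third, observe that $(r_j-r_{j+1})\log N_j\gtrsim\delta\log N_0$, uniformly in $j$. So \eqref{eq:b1} bounds it by
\[
CN_j^{-A}\sum_{\nu>\Lambda_j}\nu^{r_{j+1}-r_j}L_\nu\le N_j^{-2A}.
\]
This proves \eqref{eq:ind} for $j+1$.

Now restrict to $\bigcap_jG_j$ and set $\zeta=\mathbf 1$. By \eqref{eq:hyp} and \eqref{eq:ind}, $h_j+w_j$ converges in $X_s$, uniformly in $M$, to a solution $v^M\in U_s$ of \eqref{eq:fixed}. Each $h_j+w_j$ is independent of $M$ for large $M$, so $v^M$ is a Cauchy sequence. By Proposition~\ref{prop:main}(c), equation \eqref{eq:fixed} has at most one solution in the convex set $U_s$. The conjugate of $v^M$ is another such solution, so $v^M$ is real.

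For the regularity, fix $M$. Each $w_{j+1}-w_j$ has compact Fourier support in $\xi$, and so does $\cS\chi(D/M)f^\omega$. Once $N_{j+1}\ge2M+\sqrt n$, a real $y_{j+1}$ acts on the mollified data as a pure translation. It then acts in the same way on $w_{j+1}-w_j$. Cauchy's estimate in $y_{j+1}$ gives
\[
\|\nabla_x^l(w_{j+1}-w_j)\|_{X_s}\lesssim N_{j+1}^{2l}N_j^{n+1-A}\le N_j^{-2},\qquad l\le n+3,
\]
and this is summable in $j$.
\end{proof}

\section{Proof of Theorems~\ref{thm:local} and~\ref{thm:global}}

The solutions given by Proposition~\ref{prop:iteration} satisfy $v^M[\cdot]\in L^\infty_t\cH^{n+3}$. So they solve \eqref{eq:wm} or \eqref{eq:z} classically, on $[-T,T]$ in the local setting and on $\R$ in the global one. Solutions of this regularity are unique, by the usual energy estimate for differences. Hence they are the $v^M$ of the theorems, and it remains to verify \eqref{eq:hyp}.

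We work on the event of Lemma~\ref{lem:linear}. The operators $\chi(D/M)$ are uniformly bounded on all our spaces. By the choice of $J$,
\[
\|h_{j+1}-h_j\|_{X_{s+\delta}}\lesssim\epsilon N_{j+J}^{-\delta}\le\epsilon N_{j+1}^{-A-1},
\]
so the second condition in \eqref{eq:hyp} holds in both settings.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\epsilon=\|f\|_{\cH^\sigma}$. Fix $R\ge1$, take $\rho,\eta$ from Proposition~\ref{prop:main}, let $N_0$ be large, and put $T=N_0^{-B}$.

Let $v'$ be the position component of $\chi(D/M)f^{(0)}(\mathbf 1)$. Its Fourier support lies in $T|\xi|\le2TN_0\le\eta$. Fix $p>n/\sigma$. By \eqref{eq:hyper} and Bernstein's inequality on unit cubes, the position component of $f^{(0)}(\mathbf 1)$ has expected $W^{\sigma,p}$ norm $O(\epsilon)$. So outside an event of probability $O(\epsilon/R)$, Sobolev's inequality gives $\|v'\|_{L^\infty}\le R$ for all $M$.

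Suppose that $\hat F$ is supported in $|\xi|\le N$, where $1\le N\le1/T$. Then $\cS F-F_0$ is $\vartheta$ times the difference between the free solution and its initial position. Plancherel's theorem and \eqref{eq:bern} give
\begin{equation}\label{eq:slow}
\|\cS F-F_0\|_{X_{s+\delta}}\lesssim TN^{n+1}\|F\|_{\cH^s}.
\end{equation}
For wave maps, the same bound holds for the rescaled derivatives $\partial\cS F$ and $\Box\cS F$ in $L^\infty$. By \eqref{eq:slow} and Lemma~\ref{lem:linear},
\[
\|h_j-v'\|_{X_{s+\delta}}\lesssim\epsilon TN_0^{n+2}+\epsilon N_0^{-\delta}.
\]
Hence $h_j\in U$ for large $N_0$.

Finally, $h_0$ has Fourier support in $|\xi|\le2N_J$, and its datum has norm $O(\epsilon N_0)$ in $\cH^{s+3\delta}$. We apply the last assertion of Lemma~\ref{lem:wm} or~\ref{lem:hwm}, with $a=b=h_0$ and $p_1=2$. It gives
\[
\|\cN(h_0)\|_{Y_{s+\delta}}\lesssim_R\epsilon^2T^{1/2}N_J^{n+3}=\epsilon^2N_J^{-1}N_0^{-A}.
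\]
This completes the verification of \eqref{eq:hyp}.

By Proposition~\ref{prop:iteration} and \eqref{eq:embed}, the conclusion of the theorem holds for this $T$ outside an event of probability $O(\epsilon/R)+O(N_0^{-\kappa})$. Letting $N_0\to\infty$ and then $R\to\infty$, we see that almost surely it holds for some $T>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Take $N_0=\epsilon^{-1/A}$, which is large when $\epsilon$ is small. Lemma~\ref{lem:linear} gives
\[
\|h_j\|_{X_{s+\delta}}\lesssim\epsilon N_0=N_0^{1-A},
\]
so $h_j\in U$. By \eqref{eq:cubic}, $\|\cN(h_0)\|_{Y_{s+\delta}}\le CN_0^{3-3A}\le N_0^{-A}$. Thus Proposition~\ref{prop:iteration} applies, and outside an event of probability $O(\epsilon^{\kappa/A})$ the $v^M$ are global and converge in $X_s$.

By the last part of Lemma~\ref{lem:global}, their nonlinearities converge to that of the limit. The convergence holds in $L^1_tH^s$ for half-wave maps and in $L^1_t(H^{s-1}\cap\dot H^{-1})$ for wave maps. Duhamel's formula then shows that the $v^M[\cdot]$ converge in $L^\infty(\R;\cH^s)$, that the limit solves the equation, and that it scatters.
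\end{proof}

\end{document}
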